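\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Sharp estimates for singular integrals and their commutators on weighted Lebesgue spaces without doubling conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mu$ be a measure on a separable metric space that satisfies only an upper growth bound, such as $\mu(B(x,r))\le r^d$. We prove that the norm on $L^2(w)$ of a Calder\'on--Zygmund operator associated with $\mu$ is at most linear in the $A_2$ characteristic of $w$. This is the non-homogeneous form of the $A_2$ conjecture. We also prove that the norm of the commutator with an $RBMO$ function is at most quadratic. Neither the measure nor the space is assumed to be doubling. The estimates extend to $L^p(w)$, to maximal truncations and to iterated commutators, with sharp exponents. They hold for a scale of weight classes $A_p^\beta$, $\beta>d$, each of which contains the Muckenhoupt class, and they fail at $\beta=d$.
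\end{abstract}

\section{Introduction}

Let $\mu$ be a Borel measure on a metric space $(X,\rho)$. By a weight we mean a Borel function $w$ with values in $(0,\infty)$. We write $w(E)=\int_Ew\,d\mu$, and $L^p(w)$ is the Lebesgue space of the measure $w\,d\mu$. For $1<p<\infty$ we put $\sigma=w^{-1/(p-1)}$ and $\kappa=\max\{1,\frac1{p-1}\}$. The Muckenhoupt characteristic of $w$ is
\begin{equation}\label{Ap}
[w]_{A_p(\mu)}=\sup_{B\text{ ball}}\frac{w(B)\,\sigma(B)^{p-1}}{\mu(B)^p}.
\end{equation}

For Lebesgue measure, finiteness of \eqref{Ap} makes singular integrals bounded on $L^p(w)$, by Hunt, Muckenhoupt and Wheeden \cite{HMW} and Coifman and Fefferman \cite{CF}. Buckley \cite{Bu} began the study of how the norm grows with the characteristic. The sharp power $\kappa$ was obtained for the Beurling--Ahlfors operator by Petermichl and Volberg \cite{PV} and for the Hilbert transform by Petermichl \cite{Pe}. Chung \cite{Ch} showed that the commutators of the Hilbert, Riesz and Beurling--Ahlfors transforms with $BMO$ functions have the sharp power $2\kappa$, and Chung, Pereyra and P\'erez \cite{CPP} found a general principle behind this. The $A_2$ conjecture, that the power $\kappa$ is valid for every Calder\'on--Zygmund operator, was proved by Hyt\"onen \cite{Hy2}. It was extended to doubling measures on metric spaces in \cite{NRV,AV}. For later work on commutators in $\R^N$ see \cite{LLO,MRS}.

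Much of Calder\'on--Zygmund theory survives when $\mu$ is not doubling and satisfies only an upper growth bound \cite{NTV,To1,Hy1}. The basic example is the Cauchy transform of a planar measure of linear growth. Qualitative weighted estimates in this setting are due to Orobitg and P\'erez \cite{OP}, Tolsa \cite{To2}, and Hu and Yang \cite{HY}. The sharp estimates have been harder to carry over. Thiele, Treil and Volberg \cite{TTV} and Lacey \cite{La} proved the linear bound for martingale transforms on arbitrary filtrations. For singular integrals, the closest results are the following two.
\begin{itemize}
\item Conde-Alonso and Parcet \cite{CP} proved a sparse bound in which a maximal function replaces the usual averages. This costs an additional power of the characteristic.
\item Volberg and Zorin-Kranich \cite{VZ} obtained the power $\kappa$ on geometrically doubling spaces, but for a different characteristic. It combines an average over a David--Mattila cell with an average over a large ball around the cell, and the measures of these two sets need not be comparable.
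\end{itemize}
As far as we know, the linear bound in terms of \eqref{Ap} has remained open, even for the Cauchy transform. We prove it here, together with the corresponding bound for commutators.

\subsection{Non-doubling measures: main results}

From now on $X$ is a separable metric space. Balls are closed and come with a centre and a radius, and $tB$ is the concentric dilate of $B$. We assume that $\mu\ne0$ is \emph{upper doubling of order $d>0$} \cite{Hy1}. This means that there is a Borel function $\lambda:X\times(0,\infty)\to(0,\infty)$, nondecreasing in the second variable, such that
\begin{equation}\label{ud}
\mu(B(x,r))\le\lambda(x,r),\qquad \lambda(y,tr)\le C_0t^d\lambda(x,r)\quad\text{if }t\ge1,\ \rho(x,y)\le tr.
\end{equation}
The main example is $\lambda(x,r)=Cr^d$. A doubling measure is covered by $\lambda(x,r)=\mu(B(x,r))$. We do not assume that $X$ is geometrically doubling, so $X$ may for instance be an infinite-dimensional Hilbert space.

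\begin{definition}\label{CZ}
A bounded operator $T$ on $L^2(\mu)$ is a \emph{Calder\'on--Zygmund operator} if there is a Borel kernel $K$ with the following properties.
\begin{enumerate}
\item[(a)] $\int Tf\,g\,d\mu=\iint K(x,y)f(y)g(x)\,d\mu(y)d\mu(x)$ whenever $f,g\in L^2(\mu)$ have bounded supports at positive distance.
\item[(b)] There is a nondecreasing $\omega$ with $\int_0^1\omega(t)\frac{dt}t<\infty$ such that, for $x\neq y$ and $\rho(x,x')\le\frac12\rho(x,y)$,
\[
|K(x,y)|\le\frac{C_K}{\lambda(x,\rho(x,y))},\qquad
|K(x,y)-K(x',y)|\le\frac{\omega\big(\rho(x,x')/\rho(x,y)\big)}{\lambda(x,\rho(x,y))}.
\]
\item[(c)] With $T_\eps f(x)=\int_{\rho(x,y)>\eps}K(x,y)f(y)\,d\mu(y)$ and $T^\sharp f=\sup_{\eps>0}|T_\eps f|$, we have $\mu(\{T^\sharp f>t\})\le C_T\|f\|_{L^1(\mu)}/t$ for all $f\in L^1(\mu)$ and $t>0$.
\end{enumerate}
\end{definition}

Condition (c) is automatic in the standard situations. Suppose that $\lambda(x,r)=Cr^d$, and that (b) holds for $K$ and its transpose with $\omega(t)=Ct^\alpha$, $\alpha>0$. Then boundedness on $L^2(\mu)$ implies (c) on every separable metric space, by a theorem of Nazarov, Treil and Volberg \cite{NTV}. For general $\lambda$ on geometrically doubling spaces see \cite{HLYY}.

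We measure weights with a characteristic smaller than \eqref{Ap}. For $\beta\ge d$ put
\begin{equation}\label{Apb}
\mu_\beta(B)=\sup_{t\ge1}t^{-\beta}\mu(tB),\qquad
[w]_{A_p^\beta}=\sup_B\frac{w(B)\,\sigma(B)^{p-1}}{\mu_\beta(B)^p},
\end{equation}
and let $A_p^\beta$ be the class of weights for which this is finite. Clearly $[w]_{A_p^\beta}\le[w]_{A_p(\mu)}$. Since $\mu(tB)\le t^\beta\mu_\beta(B)$, the quantity \eqref{Apb} is also bounded, up to a constant, by the characteristics with $\mu(tB)$ in the denominator for a fixed $t$, which are used in \cite{HY}. In $\R^N$ it is likewise bounded by the characteristic taken over cubes.

\begin{theorem}\label{T1}
Let $T$ be a Calder\'on--Zygmund operator, $1<p<\infty$ and $\beta>d$. For all $w\in A_p^\beta$ and all bounded $f$ of bounded support,
\[
\|Tf\|_{L^p(w)}+\|T^\sharp f\|_{L^p(w)}\le C\,[w]_{A_p^\beta}^{\kappa}\|f\|_{L^p(w)}\le C\,[w]_{A_p(\mu)}^{\kappa}\|f\|_{L^p(w)}.
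\]
The constant depends only on $p,\beta,d,C_0$, the constants in Definition \ref{CZ} and $\|T\|_{L^2(\mu)\to L^2(\mu)}$.
\end{theorem}

For commutators the natural symbols are those of Tolsa's space $RBMO$ \cite{To1,Hy1}.

\begin{definition}\label{RBMO}
Let $b:X\to\C$ be integrable on balls. We let $\|b\|_*$ be the infimum of all $\Gamma$ for which there are numbers $b_B$ such that
\begin{enumerate}
\item[(i)] $\int_B|b-b_B|\,d\mu\le\Gamma\mu(2B)$ for every ball $B$;
\item[(ii)] $|b_B-b_{B'}|\le\Gamma\big(1+\int_{2B'\setminus B}\lambda(x,\rho(x,y))^{-1}d\mu(y)\big)$ whenever $B=B(x,r)$, $B'=B(x',r')$ and $\rho(x,x')+r\le r'$;
\item[(iii)] $\liminf_{r\to0}|b(x)-b_{B(x,r)}|\le\Gamma$ for almost every $x$.
\end{enumerate}
\end{definition}

On a geometrically doubling space, such as $\R^N$, (iii) follows from (i) up to a constant, by differentiation along doubling balls \cite{Hy1}. There $\|b\|_*\le C\|b\|_{RBMO}$. On a general space (iii) takes the place of the differentiation theorem.

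Put $T_b^0=T$ and $T_b^m=[b,T_b^{m-1}]$. Let $T^m_{b,\eps}$ and $T_b^{m,\sharp}$ be defined as in Definition \ref{CZ}(c), with the kernel $(b(x)-b(y))^mK(x,y)$.

\begin{theorem}\label{T2}
Under the hypotheses of Theorem \ref{T1}, for every $m\ge1$ and every $b$ with $\|b\|_*<\infty$,
\[
\|T_b^mf\|_{L^p(w)}+\|T_b^{m,\sharp}f\|_{L^p(w)}\le C^{m+1}m!\,\|b\|_*^m\,[w]_{A_p^\beta}^{(m+1)\kappa}\|f\|_{L^p(w)},
\]
where $C$ depends on the same quantities as before.
\end{theorem}

The exponents in both theorems are sharp, and Theorem \ref{T1} is false for $\beta=d$.

\subsection{The Cauchy transform case}

Let $\mu$ be a measure on $\C$ with $\mu(B(x,r))\le Cr$. Suppose that the truncations of the Cauchy integral $\int(x-y)^{-1}f(y)\,d\mu(y)$ are uniformly bounded on $L^2(\mu)$, and let $\mathcal C$ be a weak limit of them. By \cite{NTV}, $\mathcal C$ is a Calder\'on--Zygmund operator with $d=1$. Our theorems give the following.

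\begin{corollary}
For every $w\in A_2(\mu)$ and $b\in RBMO$,
\[
\|\mathcal C\|_{L^2(w)\to L^2(w)}\le C[w]_{A_2(\mu)},\qquad
\|[b,\mathcal C]\|_{L^2(w)\to L^2(w)}\le C[w]^2_{A_2(\mu)}\|b\|_{RBMO}.
\]
\end{corollary}

The same holds for the $d$-dimensional Riesz transforms of a measure in $\R^N$ with growth of order $d$, when they are bounded on $L^2(\mu)$.

The difficulty is already present in this case. Around a given point, the scales at which $\mu$ is doubling can be separated by arbitrarily long stretches of scales at which it is not. We shall prove a pointwise bound
\begin{equation}\label{dom}
T^\sharp(f\sigma)\le C\sum_{B\in\Sp}\Big(f_Ba_B\,\chi_{5B}+\sum_{j\ge0}N_{B,j}\Big).
\end{equation}
Here $\Sp$ is a sparse family of doubling balls, $f_Ba_B$ is a weighted average of $f$ near $B$, and $N_{B,j}$ is the contribution of the $j$th scale of a non-doubling stretch.

There are two new ingredients. The first is a way of selecting $\Sp$ that needs no dyadic cubes. The second is the treatment of $N_{B,j}$. We do not try to dominate it by averages. Instead we include the weight in the stopping rule, and interpolate between an $L^\infty$ bound that grows with $j$ and a weighted weak type bound that decays with $j$.

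The other ingredients are borrowed. Stopping on level sets of maximal truncations comes from Lacey \cite{La} and Lerner \cite{Le}. The decay of density along non-doubling scales is used in \cite{To1,VZ}, and maximal functions with enlarged denominators in \cite{NTV}. The final summation follows Cruz-Uribe, Martell and P\'erez \cite{CMP} and Moen \cite{Mo}. Theorem \ref{T2} uses the conjugation method of \cite{CRW,CPP}. For this last step the classes $A_p^\beta$ are needed even if one starts from $w\in A_p(\mu)$, because $RBMO$ is in general not contained in the classical $BMO(\mu)$.

Section 2 fixes notation. Section 3 proves the estimates attached to a single ball. Section 4 contains the selection lemma and two lemmas on weights. Theorem \ref{T1} is proved in Section 5 and Theorem \ref{T2} in Section 6. Section 7 gives the examples for sharpness.

\section{Preliminaries and Notation}

The letters $c,C$ denote positive constants that depend only on the quantities listed in Theorem \ref{T1}. Since $X$ is separable, the complement of the support of $\mu$ is null. We discard it, so that every ball has positive measure.

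Fix $\beta>d$. Put $r_k=10^{-k}$ for $k\in\mathbb Z$, and say that a ball of radius $r_k$ has \emph{level} $k$. Define
\[
v_k(x)=\max_{i\ge0}\,10^{-i\beta}\mu(B(x,r_{k-i})).
\]
By \eqref{ud} the terms tend to zero, so the maximum is attained. Moreover
\begin{equation}\label{vl}
v_k(x)\le C_0\lambda(x,r_k),\qquad v_k(x)\le\mu_\beta(B(x,r_k)).
\end{equation}
For $t\ge1$ we have $\mu(B(x,tr_k))\le(10t)^\beta v_k(x)$. Hence, for $u\ge1$,
\begin{equation}\label{vd}
\mu(B(y,r))\le\mu_\beta(B(y,r))\le(20u)^\beta v_k(x)\qquad\text{if }\rho(x,y)\le ur_k,\ r\le ur_k.
\end{equation}

\begin{definition}
The ball $B(x,r_k)$ is \emph{regular} if $v_k(x)=\mu(B(x,r_k))$.
\end{definition}

A regular ball satisfies $\mu(10B)\le10^\beta\mu(B)$ and $\mu_\beta(50B)\le C\mu(B)$. If the maximum defining $v_k(x)$ is attained at $i$, then $B(x,r_{k-i})$ is regular. So every point is the centre of arbitrarily large regular balls. Applying H\"older's inequality on one of them shows that $[w]_{A_p^\beta}\ge c$ for every weight.

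We have $v_k(x)=\max\{\mu(B(x,r_k)),10^{-\beta}v_{k-1}(x)\}$. Therefore, if none of the balls $B(x,r_n)$ with $i<n\le i+j$ is regular, then
\begin{equation}\label{decay}
v_{i+j}(x)=10^{-j\beta}v_i(x)\le C_0^2\,10^{-j(\beta-d)}\lambda(x,r_{i+j}).
\end{equation}

We use the elementary covering lemma: every family of balls with bounded radii has a countable disjoint subfamily whose fivefold dilates cover the union of the family. It gives two maximal estimates. First, since $v_k(x)\ge10^{-\beta}\mu(B(x,5r_k))$, the operator
\[
Mh(x)=\sup_k\frac1{v_k(x)}\int_{B(x,r_k)}|h|\,d\mu
\]
satisfies $\mu(\{Mh>t\})\le10^\beta\|h\|_{L^1(\mu)}/t$. Second, let $\nu$ be a measure that is positive and finite on balls, and let $\mathcal B$ be a countable family of balls with bounded radii. Then
\begin{equation}\label{Mnu}
M^\nu h=\sup_{P\in\mathcal B}\frac{\chi_P}{\nu(5P)}\int_P|h|\,d\nu
\end{equation}
is of weak type $(1,1)$ and bounded on $L^\infty(\nu)$, both with constant one. So it is bounded on $L^r(\nu)$ for $r>1$, with a constant depending only on $r$.

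\begin{lemma}\label{cont}
If $h\in L^1(\mu)$ and $\rho(x,y)\le r$, then $|T_{2r}h(x)-T_{2r}h(y)|\le CMh(y)$.
\end{lemma}

\begin{proof}
By \eqref{ud} and \eqref{vl}, $\int_{B(y,t)}|h|\,d\mu\le C\lambda(y,t)Mh(y)$ for all $t>0$. Splitting into the annuli $2^ir<\rho(y,z)\le2^{i+1}r$, we get
\[
\int_{\rho(y,z)>2r}|K(x,z)-K(y,z)||h(z)|\,d\mu(z)\le C\sum_{i\ge1}\omega(2^{-i})Mh(y)\le CMh(y).
\]
It remains to integrate $|K(x,z)h(z)|$ over the set where exactly one of $\rho(x,z)$ and $\rho(y,z)$ exceeds $2r$. There $\rho(x,z)>r$ and $\rho(y,z)\le3r$, so the integral is at most $CMh(y)$.
\end{proof}

\section{Linear bound for $T^\sharp$, part I}

Fix $w\in A_p^\beta$ and write $Q=[w]_{A_p^\beta}$. Both $w$ and $\sigma$ are finite on balls. Since $\|f\sigma\|_{L^p(w)}=\|f\|_{L^p(\sigma)}$, our aim is to prove
\begin{equation}\label{goal}
\|T^\sharp(f\sigma)\|_{L^p(w)}\le CQ^\kappa\|f\|_{L^p(\sigma)}
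\end{equation}
for every $f\in L^p(\sigma)$ of bounded support. Fix such an $f$. Choose exponents $1<s<p<q$ so close to $p$ that
\begin{equation}\label{gamma}
\gamma:=p(\beta-d)-d(q-p)-(d+1)\frac{p-s}{s-1}>0.
\end{equation}

To a regular ball $B$ we attach the numbers
\[
\Sigma_B=\sigma(50B),\qquad a_B=\frac{\Sigma_B}{\mu(B)},\qquad W_B=\frac{Q\,\mu(B)^p}{\Sigma_B^{\,p-1}},\qquad
f_B=\Big(\frac1{\Sigma_B}\int_{10B}|f|^s\sigma\,d\mu\Big)^{1/s}.
\]
Regularity and the definition of $Q$ give
\begin{equation}\label{wW}
w(50B)\le CW_B.
\end{equation}
If $f_B=0$, we put $\Omega_B=\emptyset$ and $N_{B,j}=0$, and the two lemmas below are trivial. Otherwise let
\[
h_B=f\sigma\chi_{10B},\qquad\varphi_B=\big(1+|f/f_B|^s\big)\sigma\chi_{10B},
\]
so that
\begin{equation}\label{phi}
|h_B|\le f_B\varphi_B,\qquad\int\varphi_B\,d\mu\le2a_B\mu(B).
\end{equation}
Define the exceptional set
\[
\Omega_B=\{T^\sharp h_B>Lf_Ba_B\}\cup\{M\varphi_B>La_B\}.
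\]
By \eqref{phi} and the weak type estimates for $T^\sharp$ and $M$, we can fix the constant $L$ so that
\begin{equation}\label{small}
\mu(\Omega_B)\le\eta\,\mu(B),\qquad\text{where }\eta:=\tfrac14\,10^{-\beta}.
\end{equation}

Let $l$ be the level of $B$. For $x\in5B$ and $j\ge0$, call $n\ge l$ \emph{$j$-admissible} for $x$ if
\begin{equation}\label{adm}
v_n(x)\le C_110^{-j(\beta-d)}\lambda(x,r_n)\qquad\text{and}\qquad
\int_{B(x,2r_n)}\varphi_B\,d\mu\le C_110^{jd}a_B\lambda(x,r_n).
\end{equation}
The constant $C_1$ is fixed in the next proof. Put
\[
N_{B,j}(x)=\sup\Big\{\frac1{\lambda(x,r_n)}\int_{B(x,2r_n)}|h_B|\,d\mu:\ n\text{ is $j$-admissible for }x\Big\}.
\]
We let $N_{B,j}(x)=0$ if there is no such $n$ or if $x\notin5B$.

\begin{lemma}\label{point}
Let $x\in5B$ and $l<l'\le\infty$, with the convention $r_\infty=0$. Suppose that no regular ball $B(x,r_k)$ with $l<k<l'$ is contained in $\Omega_B$. Then for every $\eps>0$ with $2r_{l'}\le\eps\le2r_l$,
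\[
|T_\eps(f\sigma)(x)-T_{2r_l}(f\sigma)(x)|\le Cf_Ba_B+C\sum_{j\ge0}N_{B,j}(x).
\]
\end{lemma}

\begin{proof}
Since $B(x,2r_l)\subset10B$, we may replace $f\sigma$ by $h_B$ on the left. Call an integer $i\in[l,l')$ an \emph{anchor} if $i=l$ or $B(x,r_i)$ is regular. We claim that at every anchor
\begin{equation}\label{anchor}
|T_{2r_i}h_B(x)|\le Cf_Ba_B,\qquad\int_{B(x,2r_i)}\varphi_B\,d\mu\le Ca_B\lambda(x,r_i).
\end{equation}
For $i=l$ this follows from \eqref{phi}, the size of $K$, and $\mu(B)\le C\lambda(x,r_l)$. For $i>l$ there is a point $y\in B(x,r_i)\setminus\Omega_B$. Both $T^\sharp h_B(y)$ and $Mh_B(y)$ are at most $Lf_Ba_B$, so Lemma \ref{cont} gives the first bound. Also $B(x,2r_i)\subset B(y,r_{i-1})$, so the integral in \eqref{anchor} is at most $La_Bv_{i-1}(y)\le Ca_B\lambda(x,r_i)$. This proves the claim.

Choose $k\in[l,l')$ with $2r_{k+1}\le\eps\le2r_k$, and let $i$ be the largest anchor not exceeding $k$. By the size of $K$,
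\[
|T_\eps h_B(x)-T_{2r_i}h_B(x)|\le C\sum_{j=0}^{k-i}\frac1{\lambda(x,r_{i+j})}\int_{B(x,2r_{i+j})}|h_B|\,d\mu.
\]
If $C_1$ is large enough, the index $i+j$ in this sum is $j$-admissible for $x$. Indeed, the first condition in \eqref{adm} is \eqref{decay}. The second follows from \eqref{anchor} and $\lambda(x,r_i)\le C_010^{jd}\lambda(x,r_{i+j})$. So the sum is at most $\sum_jN_{B,j}(x)$. Using \eqref{anchor} at the anchors $i$ and $l$ finishes the proof.
\end{proof}

Pointwise, $N_{B,j}$ may be as large as $10^{jd}f_Ba_B$. The next lemma shows that it is nevertheless exponentially small in $L^q(w)$.

\begin{lemma}\label{chain}
With $\delta=\min\{1,\gamma/q\}$,
\[
\|N_{B,j}\|_{L^q(w)}\le C\,10^{-j\delta}f_Ba_BW_B^{1/q}.
\]
\end{lemma}

\begin{proof}
Let $\Lambda=10^{j(d+1)/(s-1)}$. Write $f\chi_{10B}=f_1+f_2$, where $f_1$ is the part on which $|f|\le\Lambda f_B$. For $e=1,2$, let $f_Ba_BU_e$ be the function obtained by replacing $h_B$ with $f_e\sigma$ in the definition of $N_{B,j}$, with the same admissible indices. Then $N_{B,j}\le f_Ba_B(U_1+U_2)$.

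We have $|f_2|\sigma\le\Lambda^{1-s}f_B\varphi_B$. By the second condition in \eqref{adm},
\[
U_2\le C_110^{jd}\Lambda^{1-s}\chi_{5B}=C_110^{-j}\chi_{5B}.
\]
So $\|U_2\|_{L^q(w)}\le C10^{-j}W_B^{1/q}$ by \eqref{wW}. The same condition and \eqref{phi} give $U_1\le C_110^{jd}$.

Suppose that $U_1(x)>t$. Then there is a $j$-admissible $n$ such that the ball $P=B(x,2r_n)$ satisfies
\[
\big(tf_Ba_B\lambda(x,r_n)\big)^p\le\Big(\int_P|f_1|\sigma\,d\mu\Big)^p\le\sigma(P)^{p-1}\int_P|f_1|^p\sigma\,d\mu.
\]
By \eqref{vd} and the first condition in \eqref{adm},
\[
w(5P)\,\sigma(P)^{p-1}\le Q\mu_\beta(5P)^p\le CQ\,10^{-jp(\beta-d)}\lambda(x,r_n)^p.
\]
Together these give
\[
w(5P)\le CQ\,10^{-jp(\beta-d)}(tf_Ba_B)^{-p}\int_P|f_1|^p\sigma\,d\mu.
\]
Apply the covering lemma to the balls $P$. Since $\int|f_1|^p\sigma\,d\mu\le\Lambda^{p-s}f_B^p\Sigma_B$ and $Q\Sigma_Ba_B^{-p}=W_B$, we obtain
\[
w(\{U_1>t\})\le Ct^{-p}\,10^{-jp(\beta-d)}\Lambda^{p-s}W_B.
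\]
Multiply by $qt^{q-1}$ and integrate over $0<t<C_110^{jd}$. By \eqref{gamma} the result is $\int U_1^qw\,d\mu\le C10^{-j\gamma}W_B$.
\end{proof}

\section{Lemmas on sparse families}

The first lemma replaces the usual stopping time on dyadic cubes. It is easy to make the balls descending from one ball pack well. The problem is that balls from different lines of descent may pile up at the same place. We prevent this by letting each selected ball take over all points near it, whichever ball they belonged to before.

\begin{lemma}\label{select}
Suppose that to each regular ball $B$ we have assigned a Borel set $\Omega_B$ satisfying \eqref{small}. Let $B_0$ be a regular ball of level $k_0$. Then there is a countable family $\Sp$ of regular balls, with centres in $B_0$ and levels at least $k_0$, with the following properties.
\begin{enumerate}
\item[(a)] There are pairwise disjoint Borel sets $E_B\subset B$, $B\in\Sp$, with $\mu(E_B)\ge\frac12\mu(B)$.
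\item[(b)] For each $x\in B_0$ there is a finite or infinite sequence $B^0=B_0,B^1,\dots$ in $\Sp$, with levels $k_0<k_1<\cdots$, such that $x\in5B^i$ and no regular ball $B(x,r_k)$ with $k_i<k<k_{i+1}$ is contained in $\Omega_{B^i}$. If $B^i$ is the last term, we put $k_{i+1}=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ge k_0$ we define a family $\Sp_k$ of disjoint regular balls of level $k$, and for each $x\in B_0$ an \emph{owner} $o_k(x)\in\Sp_{k_0}\cup\dots\cup\Sp_k$ with $x\in5o_k(x)$. Start with $\Sp_{k_0}=\{B_0\}$ and $o_{k_0}(x)=B_0$.

Let $k>k_0$. Call $x\in B_0$ a \emph{candidate} if $B(x,r_k)$ is regular and contained in $\Omega_{o_{k-1}(x)}$. Choose a maximal set of candidates with mutual distances greater than $2r_k$. It is countable, by separability. Let $\Sp_k$ consist of the balls $B(x,r_k)$ centred at the chosen points, and call $o_{k-1}(x)$ the \emph{parent} of $B(x,r_k)$. Now let $x\in B_0$ be arbitrary. If $x\in5B$ for some $B\in\Sp_k$, let $o_k(x)$ be one such $B$. Otherwise let $o_k(x)=o_{k-1}(x)$.

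Put $\Sp=\bigcup_k\Sp_k$. By maximality, every candidate at step $k$ changes owner at that step. So the successive owners of $x$ have property (b). The construction also shows the following.
\begin{equation}\label{own}
\text{If }B\in\Sp_k\text{ and }x\in B_0\cap5B,\text{ then }o_n(x)\text{ has level at least }k\text{ for all }n\ge k.
\end{equation}

We claim that the children of a ball $B\in\Sp$ are pairwise disjoint. This is clear for children of the same level. Suppose that children $B'\in\Sp_k$ and $B''\in\Sp_n$ meet, where $k<n$. Then the centre of $B''$ lies in $5B'$. By \eqref{own} the parent of $B''$ has level at least $k$, which is false because $B$ has level less than $k$. This proves the claim. The children of $B$ lie in $\Omega_B$, so their total measure is at most $\eta\mu(B)$. Iterating, we find
\begin{equation}\label{desc}
\sum_{B'\text{ a proper descendant of }B}\mu(B')\le\frac\eta{1-\eta}\mu(B)\le2\eta\mu(B).
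\end{equation}

Fix $B\in\Sp_k$ with centre $z$, and let $B'\in\Sp$ be a ball of level greater than $k$ that meets $B$. In the sequence formed by $B'$, its parent, its grandparent and so on, the levels strictly decrease. Let $P$ be the last ball in this sequence with level greater than $k$. The centre of a ball lies in the fivefold dilate of its parent. So the centre of $P$ is at distance at most
\[
r_k+r_{k+1}+5\sum_{n>k}r_n<2r_k
\]
from $z$. By \eqref{own}, the parent of $P$ has level at least $k$, and hence exactly $k$. Its centre is within $7r_k$ of $z$, so it is contained in $10B$.

Thus every such $B'$ is a proper descendant of a ball of $\Sp_k$ contained in $10B$. These balls are disjoint. By \eqref{desc} and the regularity of $B$,
\[
\sum_{B'}\mu(B')\le2\eta\mu(10B)\le2\eta10^\beta\mu(B)=\tfrac12\mu(B).
\]
Property (a) follows, with $E_B$ equal to $B$ minus the union of all balls of $\Sp$ of higher level.
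\end{proof}

\begin{lemma}\label{wts}
Let $B$ be regular, and let $E\subset B$ satisfy $\mu(E)\ge\frac12\mu(B)$. Then
\[
w(50B)\le CQ\,w(E),\qquad\sigma(50B)\le CQ^{\frac1{p-1}}\sigma(E),\qquad
a_BW_B\le CQ^\kappa\sigma(E)^{1/p}w(E)^{1/p'}.
\]
\end{lemma}

\begin{proof}
Put $\xi=\sigma(E)/\Sigma_B$ and $\zeta=w(E)/W_B$. Then $\xi\le1$, and $\zeta\le C$ by \eqref{wW}. H\"older's inequality gives
\[
2^{-p}\mu(B)^p\le w(E)\sigma(E)^{p-1}=\xi^{p-1}\zeta\,Q\mu(B)^p.
\]
So $\xi^{p-1}\zeta\ge2^{-p}/Q$, and the first two estimates follow. Next,
\[
a_BW_B=Q^{1/p}\Sigma_B^{1/p}W_B^{1/p'}=Q^{1/p}\xi^{-1/p}\zeta^{-1/p'}\sigma(E)^{1/p}w(E)^{1/p'}.
\]
The number $\tau=\kappa-1/p$ satisfies $\tau\ge1/p'$ and $(p-1)\tau\ge1/p$. Hence $\xi^{-1/p}\zeta^{-1/p'}\le C(\xi^{p-1}\zeta)^{-\tau}\le CQ^\tau$.
\end{proof}

The last lemma is needed only for commutators.

\begin{lemma}\label{count}
Let $\Sp$ be as in Lemma \ref{select}, and put $H=\sum_{B\in\Sp}\chi_{5B}$. Suppose that a measure $\nu$ satisfies $\nu(50B)\le D\nu(E_B)$ for all $B\in\Sp$. Then $\int_{B_0}e^{H/(2D)}d\nu\le2\nu(2B_0)$.
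\end{lemma}

\begin{proof}
For $n\ge1$ we have $\int H^nd\nu\le n!\sum\nu(50B_n)$. The sum is over all sequences $B_1,\dots,B_n$ in $\Sp$ with nonincreasing radii such that $5B_{i+1}$ meets $5B_i$. In such a sequence $B_{i+1}\subset11B_i$. So, for fixed $B_i$,
\[
\sum_{B_{i+1}}\nu(50B_{i+1})\le D\sum_{B_{i+1}}\nu(E_{B_{i+1}})\le D\nu(50B_i).
\]
All balls of $\Sp$ lie in $2B_0$, so in the same way $\sum_{B_1}\nu(50B_1)\le D\nu(2B_0)$. Thus $\int H^nd\nu\le n!D^n\nu(2B_0)$. Now sum the exponential series.
\end{proof}

\section{Linear bound for $T^\sharp$, part II}

\subsection{Proof of (\ref{goal})}

Let $B_0$ be a regular ball, of level $k_0$, that contains the support of $f$. Apply Lemma \ref{select} with the sets $\Omega_B$ of Section 3.

Fix $x\in B_0$, and take the sequence $B^i$ from Lemma \ref{select}(b). For $\eps\ge2r_{k_0}$ we have $T_\eps(f\sigma)(x)=0$. Every smaller $\eps>0$ satisfies $2r_{k_{i+1}}\le\eps\le2r_{k_i}$ for some $i$. Write $T_\eps(f\sigma)(x)$ as a telescoping sum over the radii $2r_{k_0},\dots,2r_{k_i},\eps$, and apply Lemma \ref{point} to each difference. This proves \eqref{dom} on $B_0$.

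Let $g\ge0$ belong to $L^{p'}(w)$, and put
\[
g_B=\Big(\frac1{w(50B)}\int_{10B}g^{q'}w\,d\mu\Big)^{1/q'}.
\]
By \eqref{wW} and Lemma \ref{chain}, the term of \eqref{dom} indexed by $B$ has $L^q(w)$ norm at most $Cf_Ba_BW_B^{1/q}$. It is supported in $5B$, and $\|g\chi_{5B}\|_{L^{q'}(w)}\le Cg_BW_B^{1/q'}$. H\"older's inequality and Lemma \ref{wts} therefore give
\begin{align*}
\int_{B_0}T^\sharp(f\sigma)\,g\,w\,d\mu
&\le C\sum_{B\in\Sp}f_Bg_B\,a_BW_B\\
&\le CQ^\kappa\Big(\sum_{B\in\Sp}f_B^p\,\sigma(E_B)\Big)^{1/p}\Big(\sum_{B\in\Sp}g_B^{p'}w(E_B)\Big)^{1/p'}.
\end{align*}
Use the operators \eqref{Mnu} with $\mathcal B=\{10B:B\in\Sp\}$. On $E_B$ we have $f_B^s\le M^\sigma(|f|^s)$. The sets $E_B$ are disjoint and $p/s>1$, so
\[
\sum_{B\in\Sp}f_B^p\,\sigma(E_B)\le\int\big(M^\sigma(|f|^s)\big)^{p/s}\sigma\,d\mu\le C\|f\|^p_{L^p(\sigma)}.
\]
Since $q'<p'$, the second sum is at most $C\|g\|_{L^{p'}(w)}^{p'}$ for the same reason. Take the supremum over $g$ of norm one, and let $B_0$ increase to $X$ through concentric regular balls. This proves \eqref{goal}. Equivalently,
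\begin{equation}\label{sharpest}
\|T^\sharp F\|_{L^p(w)}\le C[w]_{A_p^\beta}^\kappa\|F\|_{L^p(w)}\qquad\text{for all }F\in L^p(w)\text{ of bounded support.}
\end{equation}

\subsection{Proof of Theorem \ref{T1}}

It remains to pass from $T^\sharp$ to $T$. By \eqref{sharpest} with $w=1$ and $p=2$, the operators $T_\eps$ are uniformly bounded on $L^2(\mu)$. This space is separable, so along some sequence $\eps_i\to0$ they converge in the weak operator topology to an operator $T_0$.

Let $R=T-T_0$. Then $\int Rf\,g\,d\mu=0$ whenever $f$ and $g$ have bounded supports at positive distance. Any two disjoint bounded Borel sets can be approximated in measure, from inside, by closed sets at positive distance from each other. Hence $\chi_{X\setminus E}R\chi_E=0$ for every Borel set $E$. So $R$ commutes with multiplication by characteristic functions, and is itself multiplication by a function $a$ with $\|a\|_\infty\le C$. Thus
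\begin{equation}\label{limit}
T_{\eps_i}f\to Tf-af\quad\text{weakly in }L^2(\mu),\qquad f\in L^2(\mu).
\end{equation}
For bounded $f$ of bounded support it follows that $|Tf|\le T^\sharp f+C|f|$ almost everywhere. Since $Q\ge c$, Theorem \ref{T1} follows from \eqref{sharpest}. \qed

\section{Quadratic bound for $[b,T]$}

By homogeneity we may assume that Definition \ref{RBMO} holds with $\Gamma=1$. As before, $w\in A_p^\beta$ and $Q=[w]_{A_p^\beta}$. We begin with a weighted John--Nirenberg inequality.

\begin{proposition}\label{JN}
For every regular ball $B_0$,
\[
\int_{B_0}\exp\big(cQ^{-\kappa}|b-b_{B_0}|\big)w\,d\mu\le2w(2B_0),\qquad
\int_{B_0}\exp\big(cQ^{-\kappa}|b-b_{B_0}|\big)\sigma\,d\mu\le2\sigma(2B_0).
\]
\end{proposition}

\begin{proof}
We record two consequences of (ii). First, let $B$ and $B'$ have radii between $r$ and $10r$, and centres at distance at most $5r$. Comparing both with a common ball of radius $15r$ gives
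\begin{equation}\label{near}
|b_B-b_{B'}|\le C.
\end{equation}
Second, suppose that no ball $B(x,r_n)$ with $i<n\le k$ is regular, and let $r_{k+1}\le r\le r_i$. By \eqref{decay},
\begin{equation}\label{along}
|b_{B(x,r)}-b_{B(x,r_i)}|\le1+\sum_{n=i-1}^k\frac{\mu(B(x,r_n))}{\lambda(x,r_{n+1})}\le C+C\sum_{j\ge0}10^{-j(\beta-d)}\le C.
\end{equation}

Let $B$ be regular. By (i) and \eqref{near}, $\int_{10B}|b-b_B|\,d\mu\le C\mu(B)$. So for a suitable constant $L$ the set
\[
\Omega_B=\{M((b-b_B)\chi_{10B})>L\}
\]
satisfies \eqref{small}. Apply Lemma \ref{select} with these sets. Fix $x\in B_0$, and let $B^i$ be its sequence of balls.

Suppose that $k_i<k<k_{i+1}$ and that $P=B(x,r_k)$ is regular. Then $P\subset10B^i$, and there is a point $y\in P\setminus\Omega_{B^i}$. By (i), \eqref{vl} and \eqref{vd},
\[
\mu(P)|b_P-b_{B^i}|\le\int_P|b-b_P|\,d\mu+\int_P|b-b_{B^i}|\,d\mu\le\mu(2P)+Lv_{k-1}(y)\le C\mu(P).
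\]
So $|b_P-b_{B^i}|\le C$. The same bound holds for $P=B(x,r_{k_i})$, by \eqref{near}. Together with \eqref{along} this gives
\[
|b_{B(x,r)}-b_{B^i}|\le C\qquad\text{for all }r>0\text{ with }r_{k_{i+1}}\le r\le r_{k_i}.
\]
If $B^{i+1}$ exists, then \eqref{near} yields $|b_{B^{i+1}}-b_{B^i}|\le C$. If $B^i$ is the last term and (iii) holds at $x$, then $|b(x)-b_{B^i}|\le C$. If the sequence is infinite, then the function $H$ of Lemma \ref{count} is infinite at $x$. In all cases
\[
|b(x)-b_{B_0}|\le CH(x)\qquad\text{for almost every }x\in B_0.
\]
By Lemma \ref{wts}, Lemma \ref{count} applies to both $w\,d\mu$ and $\sigma\,d\mu$ with $D=CQ^\kappa$. The proposition follows.
\end{proof}

The next result says that multiplying $w$ by a small exponential of $b$ only lowers the index $\beta$.

\begin{proposition}\label{pert}
Let $\beta'=(\beta+d)/2$ and $w_z=w|e^{zb}|^p$. There is $c_1>0$ such that $[w_z]_{A_p^{\beta'}}\le CQ$ for all $z\in\C$ with $|z|\le c_1Q^{-\kappa}$.
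\end{proposition}

\begin{proof}
The dual weight of $w_z$ is $\sigma_z=\sigma|e^{zb}|^{-p'}$. Let $P=B(x,r)$, with $r_{k+1}<r\le r_k$. Let the maximum defining $v_k(x)$ be attained at $j$. Then $B=B(x,r_{k-j})$ is regular and contains $P$, and
\[
\mu_\beta(P)\le C10^{-j\beta}\mu(B),\qquad\mu_{\beta'}(P)\ge10^{-(j+1)\beta'}\mu(B).
\]
The product $w_z(P)\sigma_z(P)^{p-1}$ does not change when a constant is subtracted from $b$, so we may assume that $b_B=0$. Put $\theta=1-\beta'/\beta\in(0,1)$. If $c_1$ is small, H\"older's inequality and Proposition \ref{JN} give
\[
w_z(P)\le w(P)^{1-\theta}\Big(\int_Be^{p|z||b|/\theta}w\,d\mu\Big)^\theta\le w(P)^{1-\theta}\big(2w(2B)\big)^\theta.
\]
Similarly $\sigma_z(P)\le\sigma(P)^{1-\theta}(2\sigma(2B))^\theta$. Therefore
\[
w_z(P)\sigma_z(P)^{p-1}\le CQ\big(\mu_\beta(P)^{1-\theta}\mu_\beta(2B)^\theta\big)^p\le CQ\big(10^{-j\beta'}\mu(B)\big)^p\le CQ\,\mu_{\beta'}(P)^p.\qedhere
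\]
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Let $f$ be bounded with bounded support, and put $t=c_1Q^{-\kappa}$. By Proposition \ref{JN} and H\"older's inequality, $e^{t|b|}f\in L^1(\mu)$. Cauchy's formula and Fubini's theorem then give, for every $x$ and $\eps$,
\[
T^m_{b,\eps}f(x)=\frac{m!}{2\pi i}\int_{|z|=t}e^{zb(x)}T_\eps(e^{-zb}f)(x)\frac{dz}{z^{m+1}}.
\]
Take the supremum over $\eps$ and use Minkowski's inequality. Since $\beta'>d$, we can apply \eqref{sharpest} with $\beta'$ in place of $\beta$. By Proposition \ref{pert},
\[
\|T_b^{m,\sharp}f\|_{L^p(w)}\le\frac{m!}{t^m}\sup_{|z|=t}\|T^\sharp(e^{-zb}f)\|_{L^p(w_z)}\le\frac{m!}{t^m}\,CQ^\kappa\|f\|_{L^p(w)}.
\]
This is the required bound for $T_b^{m,\sharp}$.

Proposition \ref{JN} with $w=1$ shows that all powers of $b$ are integrable on balls. So
\[
T_b^mf=\sum_{n=0}^m(-1)^n\binom mn b^{m-n}T(b^nf)
\]
is well defined. Let $g$ be bounded with bounded support, and apply \eqref{limit} to each term. The terms containing $a$ cancel, and we obtain $\int T_b^mf\,g\,d\mu=\lim_i\int T^m_{b,\eps_i}f\,g\,d\mu$. Hence $|T_b^mf|\le T_b^{m,\sharp}f$ almost everywhere. \qed

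\section{Sharp bounds}

\subsection{The exponents}

The powers of the characteristic cannot be lowered, because they are already attained for Lebesgue measure. We recall the computation. It goes back to \cite{Bu} for $m=0$, to an example of P\'erez in \cite{Ch} for $m=1$, and to \cite{CPP} in general.

Take $X=\R$, $\lambda(x,r)=2r$ and $d=1$, so that $\mu_\beta=\mu$. Let $T$ be the Hilbert transform, and let $b(x)=\log|x|$, for which $\|b\|_*<\infty$. For $0<\alpha<1$ put
\[
w(x)=|x|^{(1-\alpha)(p-1)},\qquad f(y)=y^{\alpha-1}\chi_{(0,1)}(y).
\]
Then $[w]_{A_p}$ is comparable to $\alpha^{1-p}$, and $\|f\|^p_{L^p(w)}=1/\alpha$. For $x>2$,
\[
\pi T_b^mf(x)=\int_0^1\frac{\log^m(x/y)}{x-y}\,y^{\alpha-1}dy\ge\frac{m!}{x\,\alpha^{m+1}}.
\]
Since $\int_2^\infty x^{-p}w(x)\,dx\ge c/\alpha$, the norm of $T_b^m$ on $L^p(w)$ is at least $c\alpha^{-m-1}$. This is comparable to $[w]_{A_p}^{(m+1)/(p-1)}$, which proves sharpness for $p\le2$ and all $m\ge0$. The case $p>2$ follows by duality, because $T_b^m$ equals its transpose up to sign and $[\sigma]_{A_{p'}}=[w]_{A_p}^{1/(p-1)}$.

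\subsection{The range of $\beta$}

At $\beta=d$ there is no estimate at all in terms of the characteristic. Let $\mu$ be area measure on $X=[-1,1]^2$, with $\lambda(x,r)=4r$ and $d=1$. Let $T$ have the kernel $|x-y|^{-1}$. This kernel is integrable, so $T$ is a Calder\'on--Zygmund operator.

For small $\eps>0$ consider the strips $F_+=[-1,1]\times(0,\eps)$ and $F_-=[-1,1]\times(-\eps,0)$. Put $w=1/\eps$ on $F_+$, $w=\eps$ on $F_-$, and $w=1$ elsewhere. Take $p=2$. For a ball $B$ of radius $r$,
\[
w(B)+\sigma(B)\le C\min\{r,1\},\qquad\mu_1(B)\ge\tfrac\pi4\min\{r,1\}.
\]
So $[w]_{A_2^1}\le C$, uniformly in $\eps$. The function $f=\eps^{-1}\chi_{F_-}$ has $\|f\|^2_{L^2(w)}=2$. On $F_+$ we have
\[
Tf\ge\int_0^1\frac{dt}{t+2\eps}\ge\log\frac1{2\eps},
\]
and $w(F_+)=2$. Hence $\|T\|_{L^2(w)\to L^2(w)}\ge\log\frac1{2\eps}$, which is unbounded as $\eps\to0$.

We do not claim that the condition $w\in A_p^\beta$ for some $\beta>d$ is necessary. In $\R^N$, Tolsa \cite{To2} described the weights for which all Calder\'on--Zygmund operators are bounded, using conditions of Sawyer type. A sharp bound in terms of the constants in those conditions is not obtained here.

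\end{document}
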